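# The symmetric circulant travelling salesman problem is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the travelling salesman problem (TSP) is strongly NP-hard on symmetric circulant distance matrices, even when all distances lie in {0,1,2}. This settles a long-standing open problem on special cases of the TSP. The same hardness holds for the q-stripe TSP of Çela, Deineko and Woeginger, for every fixed q. For asymmetric circulant matrices, it is NP-hard to approximate the TSP within any factor less than 2.

## 1. Introduction

An n×n matrix is *circulant* if d(x,y) = c(y−x) for some function c on ℤ_n. It is symmetric if c(s) = c(−s) for all s. For a cyclic ordering x_1,…,x_n of the cities and 1 ≤ q ≤ (n−1)/2, the *q-stripe cost* is

$$\sum_{p=1}^{q}\sum_{i=1}^{n} d(x_i,x_{i+p}).$$

The case q = 1 is the classical TSP. Çela, Deineko and Woeginger [4] introduced this objective as part of the programme of determining which matrix structures make tour problems tractable.

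Circulant matrices have been a prominent gap in this programme, already for q = 1. The complexity of the circulant TSP is raised in the 1985 book on the TSP [10] and in the survey of Burkard, Deineko, van Dal, van der Veen and Woeginger [2]. De Klerk and Dobre [6] record the conjecture that the symmetric case is NP-hard. Gutekunst [11] lists the problem as open in 2025.

**Previous results.** The following problems on circulant matrices are solvable in polynomial time:

- the shortest Hamiltonian path problem (Bach, Luby and Goldwasser; see [10]);
- the symmetric bottleneck TSP (Burkard and Sandholzer [3]);
- the symmetric TSP when n is a prime (Garfinkel [8]), when n is the square of a prime, or when there are only two distance values (Beal, Bouabida, Gutekunst and Rustad [1]);
- the TSP with only two stripes of finite cost, both asymmetric (Yang, Burkard, Çela and Woeginger [15]) and symmetric (Gutekunst, Jin and Williamson [12]).

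The general symmetric case has a 2-approximation algorithm [9, 14]. Clique and colouring are NP-hard on circulant graphs [5], but no corresponding result was known for the TSP.

**New results.** Throughout, the input is the full n×n matrix, so the hardness does not come from a succinct encoding.

> **Theorem 1.** The decision version of the TSP is NP-complete on symmetric circulant matrices with entries in {0,1,2}. The same holds for the q-stripe TSP, for every fixed q ≥ 1.

For q = 1, three values are the fewest possible unless P = NP, by [1]. Adding 2 to every off-diagonal entry shows that the *metric* symmetric circulant TSP is also strongly NP-hard.

> **Theorem 2.** Unless P = NP, the TSP on asymmetric circulant matrices with nonnegative integer entries has no polynomial-time approximation algorithm with ratio less than 2.

Both theorems follow from the hardness of an intermediate problem.

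**SIX-COLOUR CYCLE.**

*Input:* an odd integer g ≥ 3 in unary, sets S_1,…,S_6 ⊆ ℤ_g∖{0}, and nonnegative integers n_1,…,n_6 with sum g and n_1 = 1.

*Question:* are there a permutation π of ℤ_g consisting of a single cycle, and a colouring of ℤ_g with exactly n_k points of colour k, such that π(x)−x ∈ S_k whenever x has colour k?

> **Theorem 3.** SIX-COLOUR CYCLE is NP-complete.

**Idea of the proof.** In a circulant instance, a step that is available at one city is available at every city. We therefore cannot place gadgets at chosen locations, and must make the tour create these locations itself.

Write π(x) = τ(x)+1. Congruences and the sign of τ force τ to have exactly two nontrivial cycles, of equal length. The first cuts the circle ℤ_g into short and long arcs. Then π is a single cycle exactly when the second visits every arc once. Visits to short arcs encode the returns of a walk in ℤ⁴ to its origin. The long arcs force all other points of that walk to have distinct first coordinates. Such walks encode three-dimensional matching.

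Section 2 constructs the walks, and Section 3 proves Theorem 3. Sections 4 and 5 enforce the directions and colour counts with one additional cyclic coordinate.

The sign of a permutation is a classical obstruction to Hamiltonicity in Cayley digraphs; see Swan's proof of Rankin's theorem [13]. The coset-by-coset view of a tour in Section 4 comes from work on the two-stripe problem; see [12].

## 2. From matchings to walks

We reduce from THREE-DIMENSIONAL MATCHING, which is NP-complete [7]. An instance consists of disjoint sets X, Y, Z of size m and distinct triples (a_j,b_j,c_j) ∈ X×Y×Z for j = 1,…,t. The question is whether some m of the triples partition X∪Y∪Z, that is, form a *perfect matching*.

Name the elements so that

$$X=\{5m+1,\dots,6m\},\quad Z=\{6m+1,\dots,7m\},\quad Y=\{9m+1,\dots,10m\}.$$

Put

$$E=X\cup Y\cup Z,\qquad F=\{1,\dots,10m\}\setminus E,\qquad H=\{\pm1,\dots,\pm10m\},$$

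$$h=16m+1,\qquad N=|H|=20m,\qquad Q=h+N=36m+1.$$

The *height* ht(p) of p ∈ ℤ⁴ is its first coordinate. We define three sets of steps in ℤ⁴.

- V_1 contains only the zero vector, the *idle step*.
- V_2 contains, for each j, the four *triple steps*

$$\begin{aligned}
v_{j,1}&=(a_j,\ j,\ 0,\ 0), & v_{j,2}&=(b_j-a_j,\ -j,\ j,\ 0),\\
v_{j,3}&=(c_j-b_j,\ 0,\ -j,\ j), & v_{j,4}&=(-c_j,\ 0,\ 0,\ -j).
\end{aligned}$$

- V_3 contains the *filler steps* (±f,0,0,0) for f ∈ F.

Set n_1 = 1, n_2 = 8m and n_3 = 28m. These numbers sum to Q.

A sequence p_0 = 0, p_1, …, p_Q in ℤ⁴ is an *admissible walk* if exactly n_k of its steps p_{i+1}−p_i lie in V_k, for k = 1,2,3. It is *closed* if p_Q = 0. An index i ∈ {0,…,Q−1} is a *hub index* if p_i = 0, and an *outer index* otherwise. An *excursion* is the part of a closed walk between two consecutive visits to the origin.

**Lemma 4.** Suppose a closed admissible walk has at least h hub indices. Then it has exactly h, and it consists of:

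- the idle step, taken at the origin;
- 2m excursions, each using v_{j,1},…,v_{j,4} in some order, for a single j;
- 14m excursions, each using two opposite filler steps.

Moreover, ht(p_i) ∈ H for every outer index i.

*Proof.* Delete the idle step. The remaining closed walk has at least h−1 = 16m excursions. The steps of each excursion sum to zero.

Fix an excursion, and let σ_k be the sum of the indices j over its steps of the form v_{j,k}, counted with multiplicity. The last three coordinates give σ_1 = σ_2 = σ_3 = σ_4. An excursion containing a triple step therefore contains at least one triple step of each of the four kinds, so there are at most 2m such excursions. Every other excursion contains at least two filler steps, so there are at most 14m of those.

Both bounds must be attained. Thus the original walk has exactly h hub indices, and the idle step is taken at the origin. The 14m filler excursions have two steps each and use all the filler steps. Each remaining excursion has exactly one triple step of each kind. These four steps have the same j because the σ_k are equal.

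The interior point of a filler excursion has height in ±F. In an excursion for the triple (a,b,c), an interior height is the sum of a nonempty proper subfamily of a, b−a, c−b, −c. Up to sign, it is either one of a, b, c ∈ E or one of

$$b-a,\quad b-c,\quad c-a,\quad a+c-b. \tag{1}$$

The four numbers in (1) lie in {1,…,5m} ⊆ F. So all interior heights lie in H. ∎

Call a closed admissible walk *good* if it has h hub indices and the heights at its N outer indices are the N elements of H.

**Lemma 5.** A good walk exists if and only if a perfect matching exists.

*Proof.* Given a perfect matching, concatenate the following excursions.

- For each chosen triple j, take v_{j,1}, v_{j,2}, v_{j,3}, v_{j,4}, and then the same four steps in reverse order. The interior heights are a_j, b_j, c_j and −c_j, −b_j, −a_j.
- For each f ∈ F, take the two filler excursions with interior heights f and −f.
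- Take the idle step.

Since |F| = 7m, this walk is admissible, and it is good.

Conversely, take a good walk and apply Lemma 4. Filler excursions visit only heights in ±F. The 6m heights in ±E must therefore occur at the 6m interior points of the triple excursions. Hence all these points have heights in ±E.

By (1), the first and last steps of a triple excursion must be v_{j,1} and v_{j,4}, in some order. The second interior height cannot be ±(a_j+c_j−b_j), so the order of the steps is 1,2,3,4 or 4,3,2,1. The excursion thus visits the heights {a_j,b_j,c_j} or their negatives. The excursions with positive heights partition E into input triples. ∎

## 3. Proof of Theorem 3

Membership in NP is clear. We construct an instance of SIX-COLOUR CYCLE that has a solution if and only if a good walk exists.

### 3.1 Encoding ℤ⁴ on a line

Let W = Q·max(10m,t) and ω = 2W+1. Every point p of an admissible walk satisfies ‖p‖_∞ ≤ W. Define the linear map

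$$\psi(\xi_0,\xi_1,\xi_2,\xi_3)=\xi_0\omega^3+\xi_1\omega^2+\xi_2\omega+\xi_3 .$$

For p ∈ ℤ⁴ with ‖p‖_∞ ≤ W, this is a balanced base-ω expansion. Hence:

- |ψ(p)| < ω⁴;
- ψ(p) = 0 only if p = 0;
- if ht(p) ≠ 0, then ψ(p) has the same sign as ht(p).

Put

$$D=h(Q+W+2),\qquad K=1+2QD\omega^4,\qquad G=h+NK,$$

and define the linear map

$$\varphi(p)=K\,\mathrm{ht}(p)-D\,\psi(p).$$

A *tiling* is a G-periodic subdivision of ℝ into closed intervals such that each period has h *short* intervals of length 1 and N *long* intervals of length K, and 0 lies in a short interval. The short and long intervals may come in any order.

**Lemma 6.** Fix a tiling. Let p ∈ ℤ⁴ satisfy ‖p‖_∞ ≤ W, and let y ∈ ℝ satisfy |y−φ(p)| ≤ Qh.

(a) If y lies in a short interval, then p = 0.

(b) If ht(p) = v with 1 ≤ v ≤ N, then y lies in the interior of the v-th long interval to the right of 0. If ht(p) = −v, then y lies in the interior of the v-th long interval to the left of 0.

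*Proof.* (a) We have |y| ≤ KW + Dω⁴ + Qh < (W+1)G. The segment between 0 and y consists of whole long intervals together with pieces of short intervals. These pieces have total length at most (W+1)h. So |y−κK| ≤ (W+1)h for some integer κ, and

$$\bigl|(\mathrm{ht}(p)-\kappa)K-D\psi(p)\bigr|\le Qh+(W+1)h<D .$$

Since D|ψ(p)| + D < K, we get ht(p) = κ. Then |ψ(p)| < 1, so p = 0.

(b) By reflection, assume that ht(p) = v. Then 1 ≤ ψ(p) < ω⁴. Since D > (Q+1)h and K > Dω⁴ + D, we obtain

$$(v-1)K+h<y<vK .$$

The v-th long interval to the right of 0 is [(v−1)K+θ, vK+θ], where θ is the total length of short pieces between 0 and this interval. As v ≤ N, these pieces lie within one period, so 0 ≤ θ ≤ h. The claim follows. ∎

### 3.2 The instance

Put

$$R=Q+2,\qquad \lambda=R^2,\qquad g=\lambda G .$$

The numbers Q and R are odd and coprime. Since h is odd and N is even, g is odd. Since K ≡ 1 (mod Q), we have G ≡ h+N ≡ 0 (mod Q). Hence QR divides g.

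Give the colours 1, 2, 3 the *masses* μ_1 = 3 and μ_2 = μ_3 = 1. Keep n_1, n_2, n_3 from Section 2, so that

$$n_1\mu_1+n_2\mu_2+n_3\mu_3=R. \tag{2}$$

For k = 1,2,3, let U_k be the set of integers u such that

$$u\equiv0 \pmod Q,\qquad u\equiv\mu_k \pmod R,\qquad |u/\lambda-\varphi(z)|\le h\ \text{ for some } z\in V_k. \tag{3}$$

For the other colours, set

$$U_4=\{-\lambda\},\ n_4=h;\qquad U_5=\{-\lambda K\},\ n_5=N;\qquad U_6=\{0\},\ n_6=g-2Q .$$

Every u ∈ U_4∪U_5 satisfies

$$u\equiv-4\pmod Q,\qquad u\equiv0\pmod R. \tag{4}$$

Finally, let S_k = {u+1 mod g : u ∈ U_k}. Every u ∈ U_k is divisible by Q or by R, so 0 ∉ S_k.

As t ≤ m³, we have g = O(m²⁵), and the instance can be written down in polynomial time.

### 3.3 A solution gives a good walk

Let π and a colouring form a solution, and define τ(x) = π(x)−1. If x has colour k, then τ(x)−x is congruent modulo g to an element of U_k. By (3) and (4), the permutation τ moves exactly the 2Q points of colours 1,…,5. Let A be the set of points of colours 4 and 5. Let B be the set of points of colours 1, 2 and 3. Both sets have size Q.

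**Step 1: A and B are the two nontrivial cycles of τ.** Consider a nontrivial cycle of τ. Suppose it contains i points of A, and its points in B have total mass μ. Its displacements sum to 0 modulo g.

Reducing modulo Q gives −4i ≡ 0, so i ∈ {0,Q}. Reducing modulo R gives μ ≡ 0, so μ ∈ {0,R} by (2). Thus the cycle contains all or none of A, and all or none of B.

It remains to exclude a single cycle on A∪B. Such a cycle has even length 2Q and would make τ an odd permutation. But τ is the composition of two g-cycles, namely π and x ↦ x−1, so τ is even.

**Step 2: A cuts the circle into Q arcs, each containing exactly one point of B.** The displacements along the cycle on A are negative and sum to −λ(h+NK) = −g. So this cycle goes around the circle ℝ/gℤ exactly once. Its points cut the circle into h short arcs of length λ and N long arcs of length λK.

Take an arc with endpoints x−L and x, where τ(x) = x−L. Suppose it contains no point of B. Then π(y) = y+1 for x−L < y < x, and π(x) = x−L+1. So π has a cycle of length L < g, a contradiction.

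There are Q arcs and Q points of B. Each arc therefore contains exactly one point of B, in its interior.

**Step 3: decoding.** Translate the solution so that 0 is a point of B in a short arc. Lift the arcs to ℝ and divide by λ. This gives a tiling.

Follow the cycle on B from 0 and lift it to integers y_0 = 0, y_1, …, y_Q with y_{i+1}−y_i ∈ U_{k_i}, where k_i is the colour of y_i mod g. Then y_Q ≡ 0 (mod g). For each difference y_{i+1}−y_i, choose z_i ∈ V_{k_i} as in (3), and put p_i = z_0+⋯+z_{i−1}. This is an admissible walk, and linearity of φ gives

$$|y_i/\lambda-\varphi(p_i)|\le Qh\qquad(0\le i\le Q).$$

The point y_i/λ lies in a short interval for i = Q and for h indices i < Q. By Lemma 6(a), the walk is closed and has at least h hub indices. By Lemma 4, it has exactly N outer indices, all with heights in H.

If two outer indices had the same height, Lemma 6(b) would put two different points of B in the same arc, contrary to Step 2. Hence the N heights are distinct, and the walk is good.

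### 3.4 A good walk gives a solution

Let p_0,…,p_Q be a good walk with p_{i+1}−p_i ∈ V_{k_i}. Use the tiling whose period [0,G] consists of [0,1],…,[h−1,h], followed by the N long intervals. Multiplying by λ gives Q arcs of ℝ/gℤ. Let A ⊆ ℤ_g be the set of their endpoints.

Assign the numbers e_i = 0,…,h−1 bijectively to the hub indices i. For each outer index i, put e_i = φ(p_i). Since λ−1 ≥ QR, the Chinese remainder theorem gives integers y_0,…,y_{Q−1} with

$$e_i<y_i/\lambda<e_i+1,\qquad y_i\equiv0\pmod Q,\qquad y_i\equiv\mu_{k_0}+\dots+\mu_{k_{i-1}}\pmod R .$$

Put y_Q = y_0. For every i we have 0 < y_i/λ − φ(p_i) < h. Therefore y_{i+1}−y_i ∈ U_{k_i} for 0 ≤ i < Q. For i = Q−1, the required congruence modulo R follows from (2).

The points y_i at hub indices lie in the interiors of the h short intervals of [0,G], one in each. By Lemma 6(b), the other points lie in the interiors of the first 10m long intervals on each side of 0, again one in each. These are N consecutive long intervals, so they represent every long arc once. Thus, modulo g, each arc contains exactly one of y_0,…,y_{Q−1}, in its interior.

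Define a permutation τ of ℤ_g and a colouring as follows.

- The right endpoint of each arc is mapped to its left endpoint. It has colour 4 if the arc is short, and colour 5 if the arc is long.
- The point y_i is mapped to y_{i+1} and has colour k_i.
- All other points are fixed and have colour 6.

Then π(x) = τ(x)+1 has the required differences and colour counts.

To see that π is a single cycle, start at y_i, and let the arc containing y_{i+1} have endpoints x−L and x. The next points visited by π are

$$y_{i+1}+1,\ \dots,\ x,\ \ x-L+1,\ \dots,\ y_{i+1}.$$

These are all the points of the half-open arc (x−L, x]. The half-open arcs partition ℤ_g. Running through i = 0,…,Q−1 therefore visits all of ℤ_g.

Together with Lemma 5, this proves Theorem 3. ∎

## 4. Proof of Theorem 1

Membership in NP is clear. Fix q ≥ 1, and take an instance of SIX-COLOUR CYCLE. We may assume g > q, since instances of bounded size can be solved directly.

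### 4.1 One congruence enforces directions and counts

Put

$$J=(g+1)^6,\qquad w_k=2J+(g+1)^{k-1}\quad(1\le k\le6),\qquad w=\sum_{k=1}^6 n_kw_k .$$

Then w = 2Jg+ρ, where 0 < ρ < J and the base-(g+1) digits of ρ are n_1,…,n_6. Set

$$\Gamma=(q+1)g,\qquad r=\Gamma w+1 .$$

**Lemma 7.** Let ε_1,…,ε_g ∈ {±1} and k_1,…,k_g ∈ {1,…,6}, and let e be an integer with |e| ≤ qg. Suppose that

$$\Gamma\sum_{i=1}^g\varepsilon_iw_{k_i}+e\equiv0\pmod r .$$

Then all ε_i are equal, and each k occurs exactly n_k times among the k_i.

*Proof.* Since g is odd, Σε_i ≠ 0. Negating all ε_i and e if necessary, assume Σε_i ≥ 1. Write

$$\Omega=\sum_i\varepsilon_iw_{k_i}=2J\sum_i\varepsilon_i+\rho',\qquad \rho'=\sum_i\varepsilon_i(g+1)^{k_i-1}.$$

We have |ρ′| < J, so 1 ≤ Ω ≤ 2w−1. As |e| < Γ, it follows that 0 < ΓΩ+e < 2r. Hence ΓΩ+e = r = Γw+1. Since |e−1| < Γ, we get Ω = w.

Now 2J(g−Σε_i) = ρ′−ρ has absolute value less than 2J. So all ε_i equal 1, and ρ′ = ρ. Comparing digits in base g+1 gives the counts. ∎

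### 4.2 The matrix

The cities are the elements of ℤ_g×ℤ_r. Since gcd(g,r) = 1, this group is cyclic of order n = gr = O(g⁹). Define d(x,y) = c(y−x), where:

- c = 0 on (0,p) for all integers p with |p| ≤ q;
- c = 1 on ±(s, Γw_k+δ) for 1 ≤ k ≤ 6, s ∈ S_k and all integers δ with |δ| ≤ q−1;
- c = 2 everywhere else.

The first two cases are disjoint because 0 ∉ S_k. Numbering the cities along the generator (1,1) makes d a symmetric circulant matrix.

Let T = q(q+1)/2. We show that a tour of q-stripe cost at most gT exists if and only if the SIX-COLOUR CYCLE instance has a solution.

A *fibre* is a set {x}×ℤ_r. Two distinct cities form a *close pair* of a tour if they are at most q steps apart on it. There are qn close pairs, and the q-stripe cost is the sum of their distances.

We need the following lemma. For the classical case q = 1, it is immediate.

**Lemma 8.** (a) Every tour has at least gT close pairs whose cities lie in different fibres. If equality holds, then every fibre occupies consecutive positions on the tour.

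(b) Let y_1,…,y_r be an ordering of ℤ_r such that y_i−y_j ∈ {±1,…,±q} whenever 1 ≤ |i−j| ≤ q. Then y_r−y_1 = ±1.

*Proof.* (a) A fibre occupies r of the gr cyclic positions. So two cyclically successive positions of the fibre are at least g > q steps apart in the direction of the tour. Cut the tour between them, and let i_1 < ⋯ < i_r be the positions of the fibre.

The positions i_a < i_b form a close pair only if i_b−i_a ≤ q, which requires b−a ≤ q. The fibre therefore contains at most (r−1)+⋯+(r−q) = qr−T close pairs. Equality requires i_{a+q}−i_a = q for all a ≤ r−q, so the positions are then consecutive. Summing over the g fibres and subtracting from qn proves (a).

(b) Consider a window I_i = {y_i,…,y_{i+q}}, where 1 ≤ i ≤ r−q. Translate it to contain 0, and represent its elements by integers in [−q,q]. As r > 3q, these integers differ pairwise by at most q. So I_i consists of q+1 consecutive residues.

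Successive windows share exactly q elements, so I_{i+1} = I_i ± 1. The sign never changes, because I_{i+2} ≠ I_i. After a translation and possibly a reflection, I_i = {i,…,i+q} for all i. Then y_1 = 1, as the only element of I_1∖I_2. Likewise y_r = r, as the only element of I_{r−q}∖I_{r−q−1}. Their difference is ±1 in ℤ_r. ∎

### 4.3 Correctness

**A cheap tour gives a solution.** Suppose a tour has cost at most gT. Cities in different fibres have distance at least 1. By Lemma 8(a), it follows that:

- each fibre is traversed in one block;
- close pairs in different fibres have distance exactly 1;
- close pairs within a fibre have distance 0.

By Lemma 8(b), the net displacement within the i-th block is (0,η_i) with η_i = ±1. The step leaving this block has the form ε_i(s_i, Γw_{k_i}+δ_i), where ε_i = ±1, s_i ∈ S_{k_i} and |δ_i| ≤ q−1. Since the tour is closed,

$$\Gamma\sum_{i=1}^g\varepsilon_iw_{k_i}+\sum_{i=1}^g(\varepsilon_i\delta_i+\eta_i)\equiv0\pmod r .$$

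The second sum has absolute value at most qg. By Lemma 7, all ε_i are equal and each colour k occurs n_k times. Reversing the tour if necessary, we may take every ε_i to be 1. The cyclic order of the fibres, with the colours k_i on its steps, is a solution of SIX-COLOUR CYCLE.

**A solution gives a cheap tour.** Visit the fibres in the order given by π. Traverse (g+1)/2 of them by r−1 steps (0,−1), for a net displacement (0,1) each. Traverse the others by r−1 steps (0,1), for a net displacement (0,−1) each. If x has colour k, leave the fibre over x by the step (π(x)−x, Γw_k).

The total displacement in the second coordinate is Γw+1 = r, so the tour closes. Close pairs within a fibre have distance 0. Each of the gT other close pairs is separated by one step between fibres and at most q−1 steps (0,±1), so it has distance 1. The total cost is gT.

This proves Theorem 1. ∎

## 5. Proof of Theorem 2

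Take an instance of SIX-COLOUR CYCLE, with J, w_k, w and ρ as in Section 4.1. Put u_1 = 3gw_1+1, and u_k = 3gw_k for k ≥ 2. Redefine

$$r=\sum_k n_ku_k=3gw+1,$$

where the second equality uses n_1 = 1. On the cyclic group ℤ_g×ℤ_r, assign:

- cost 0 to the step (0,1);
- cost 1 to each step (s, 1+u_k) with s ∈ S_k, called a *jump of colour k*;
- cost 2g to every other nonzero step.

A solution gives a tour of cost g. Traverse each fibre by steps (0,1), and follow π between fibres. The total displacement in the second coordinate is gr + Σn_ku_k ≡ 0 (mod r), so the tour closes.

Conversely, consider a tour of cost ν < 2g. It consists of steps (0,1) and ν ≥ g jumps. Let ν_k be the number of jumps of colour k, and write

$$\Omega=\sum_k\nu_kw_k=2J\nu+\rho',\qquad \rho'=\sum_k\nu_k(g+1)^{k-1}.$$

Then 0 < ρ′ < 2J, so Ω < 4Jg < 2w. Since the tour closes, the number Σν_ku_k = 3gΩ+ν_1 is divisible by r. It lies strictly between 0 and 2r, so it equals 3gw+1. As |ν_1−1| < 3g, we get Ω = w.

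Division by 2J with remainder gives ν = g and ρ′ = ρ. Comparing digits gives ν_k = n_k for all k. With exactly g jumps, each fibre is entered once, so the order of the fibres is a solution.

Thus the optimum is g for yes-instances and at least 2g for no-instances. An approximation algorithm with ratio less than 2 would distinguish these cases. ∎

## 6. Remarks

For q = 1, the threshold g in Section 4 is the combinatorial lower bound of van der Veen, van Dal and Sierksma [14] for the instances constructed here. It is therefore NP-complete even to decide whether this bound is attained. Theorem 1 also shows that linear optimization over the edge-length polytope studied in [11] is NP-hard.

Two questions remain open. Our reduction uses an unbounded number of cheap stripes, so it does not decide the case of a fixed number k ≥ 3 of finite-cost stripes. It also does not exclude a polynomial-time approximation scheme for the symmetric problem, although it excludes a fully polynomial one unless P = NP.
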